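\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ma}{\mathbf{A}}
\newcommand{\mc}{\mathbf{C}}
\newcommand{\mpp}{\mathbf{P}}
\newcommand{\mw}{\mathbf{W}}
\newcommand{\mg}{\boldsymbol{\Gamma}}
\newcommand{\opt}{\textup{OPT}}
\newcommand{\nnz}{\textup{nnz}}
\newcommand{\no}[1]{\left\lVert#1\right\rVert_1}
\newcommand{\inprod}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\Par}[1]{\left(#1\right)}
\newcommand{\tx}{\tilde{x}}
\newcommand{\win}{w_{\textup{in}}}
\newcommand{\wout}{w_{\textup{out}}}
\newcommand{\Trim}{\mathsf{Trim}}
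\newcommand{\PackCover}{\mathsf{PackCover}}

\title{Tight Iteration Bounds for Packing and Covering\\ and a Separation from Mixed Linear Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Since the work of Luby and Nisan (1993) and Young (2001), the iteration counts of width-independent parallel solvers have carried a factor $\log^2 n$ for packing and covering linear programs, and $\log^3 n$ for mixed ones. We show that both exponents are necessary for deterministic algorithms which access the constraints through matrix-vector products. For packing and covering we determine the complexity up to a constant factor: a $(1+\eps)$-approximation takes $\Theta(\eps^{-1}(\log n/\log\log n)^2)$ products, for all $n^{-1/10}\le\eps\le\frac13$. The upper bound is attained by a short algorithm doing linear work per product. This improves both the upper and the lower bound of Diakonikolas and Kornowski (2026), and closes the gap between them. For mixed packing and covering we prove a lower bound of $\Omega(\eps^{-1}(\log n/\log\log n)^3)$, so the mixed problem is strictly harder. Both lower bounds count rounds, and hold even if each round contains $n^{1/4}$ products.
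\end{abstract}

\section{Introduction}
\label{sec:intro}

We ask how many sequential steps are needed to approximately solve a linear program with nonnegative data. The question has two standard forms, which turn out to have different answers.

\textbf{Problem 1: Packing and covering.} Given $\ma\in\R_{\ge0}^{m\times n}$ with no zero column, approximate
\begin{equation}\label{eq:pc}
\opt:=\max_{x\ge0,\ \ma x\le\1}\no{x}=\min_{y\ge0,\ \ma^\top y\ge\1}\no{y}
\end{equation}
within a factor $1+\eps$. Fractional matching and fractional set cover are special cases. A solver is \emph{width-independent} if its iteration count does not depend polynomially on the entries of $\ma$. The first parallel solver of this kind \cite{LN93} takes $O(\eps^{-4}\log^2n)$ iterations on $n\times n$ instances. The exponent of $\eps^{-1}$ has since been brought down to $1$, which is optimal \cite{DK26}, but the factor $\log^2n$ has remained. The lower bound of \cite{DK26} is a logarithmic factor below their upper bound when $n=\textup{poly}(\eps^{-1})$, and it is a constant when $\eps$ is constant. This leaves open whether two logarithms are needed. We show that they are, up to a factor $(\log\log n)^2$ which can be saved.

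\textbf{Problem 2: Mixed packing and covering.} Given nonnegative matrices $\mpp$ and $\mc$ whose rows are indexed by the same variables, consider
\begin{equation}\label{eq:mixed}
\lambda^\star:=\min\left\{\lambda \mid y\ge0,\ \mpp^\top y\le\lambda\1,\ \mc^\top y\ge\1\right\}.
\end{equation}
The task is to distinguish $\lambda^\star\le1$ from $\lambda^\star>1+\eps$. Covering is the case where $\mpp$ has a single column. The parallel solvers of \cite{You01,MRWZ16} pay a third logarithm on this problem. We show that this one is needed as well.

\subsection{Previous work}

\textbf{Width-independent solvers.} We quote bounds for $n\times n$ instances and $\eps\ge n^{-O(1)}$. For Problem 1, the dependence on $\eps$ in \cite{LN93} was first improved by \cite{AO15}, and \cite{MRWZ16} reached $O(\eps^{-2}\log^2n)$ iterations. Recently, Diakonikolas and Kornowski \cite{DK26} obtained $O(\eps^{-1}\log^2n)$ matrix-vector products with nearly-linear work per product. For Problem 2, the iteration counts are $O(\eps^{-4}\log^3n)$ in \cite{You01} and $O(\eps^{-3}\log^3n)$ in \cite{MRWZ16}. Tradeoffs between rounds and large approximation ratios were studied in the distributed setting \cite{BBR04,KW05}. With unbounded messages and local computation, $O(\eps^{-1}\log n)$ distributed rounds suffice for Problem 1 \cite{KMW16}, so locality does not explain the second logarithm.

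Our algorithm tracks a monotone potential of unnormalized weights, and reads feasibility off the logarithms of those weights. This accounting is that of \cite{You01,MRWZ16}, in the mirror descent form given by \cite{JLT20}. The one-step inequality is an instance of relative smoothness \cite{BBT17,LFN18}. The idea of gaining a $\log\log$ factor by balancing large multiplicative steps against a slower process appears in \cite{BCS17}, for distributed vertex cover.

\textbf{Matrix-vector lower bounds.} Resisting oracles which add rank-one terms orthogonal to all past queries go back to \cite{Nem92}. They were applied to matrix games with additive error in \cite{KS24}; see also \cite{KOS26,WF26}. For Problem 1, \cite{DK26} proved that deterministic algorithms need $\Omega(\eps^{-1}\log\eps^{-1})$ products when $n=\textup{poly}(\eps^{-1})$. To keep the matrix nonnegative, they draw the hidden vectors from a polytope cut out by the queries. Our oracle in Section~\ref{ssec:oracle} uses the same device. What is new is the family of instances, in which the hidden vectors have nested supports and the nesting on one side is restarted many times. Hidden classes of geometrically varying sizes also underlie the locality lower bounds of \cite{KMW16}.

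\subsection{Our results}

\textbf{Packing and covering.} Our first result is a faster solver, developed in Section~\ref{sec:algo}. To our knowledge, it is the first nearly-linear work solver to use $o(\log^2n)$ iterations, even for constant $\eps$.

\begin{theorem}\label{thm:upper}
Let $\eps\in(0,1]$ and $L=8+\log\frac{mn}{\eps}$. Algorithm~\ref{alg:main} is deterministic, and returns $x,y$ feasible for \eqref{eq:pc} with $\no{y}\le(1+\eps)\no{x}$. It uses
\[O\Par{\frac1\eps\Par{\frac{L}{\log L}}^2}\]
products with $\ma$ or $\ma^\top$, and $O(m+n)$ further operations per product.
\end{theorem}

Each iteration thus takes $O(\nnz(\ma)+m+n)$ work and logarithmic depth. Section~\ref{sec:lower} gives a matching lower bound, which applies already to estimating the optimal value.

\begin{theorem}\label{thm:lower}
Let $n$ be sufficiently large and $n^{-1/10}\le\eps\le\frac13$. Any deterministic algorithm which makes at most $n^{1/4}$ matrix-vector queries per round, and $(1+\eps)$-approximates $\opt$ on all $n\times n$ instances, needs $\Omega(\eps^{-1}(\log n/\log\log n)^2)$ rounds.
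\end{theorem}

The same tools cover all larger approximation ratios (Appendix~\ref{app:ratio}).

\begin{theorem}\label{thm:ratio}
For sufficiently large $n$ and $\frac43\le\Lambda\le n$, the number of matrix-vector queries needed to deterministically $\Lambda$-approximate $\opt$ on $n\times n$ instances is $\Theta((\log n/\log(\Lambda\log n))^2)$.
\end{theorem}

\textbf{Mixed packing and covering.} In Section~\ref{sec:mixed} we nest the hard instance once more.

\begin{theorem}\label{thm:mixed}
Let $n$ be sufficiently large and $n^{-1/10}\le\eps\le\frac13$. Any deterministic algorithm which makes at most $n^{1/4}$ matrix-vector queries per round, and distinguishes $\lambda^\star\le1$ from $\lambda^\star>1+\eps$ on all instances with $n$ variables and $n$ constraints, needs $\Omega(\eps^{-1}(\log n/\log\log n)^3)$ rounds.
\end{theorem}

With Theorem~\ref{thm:upper}, this separates the two problems at every accuracy in the stated range. For constant $\eps$, it matches \cite{You01,MRWZ16} up to a factor $(\log\log n)^3$. We do not determine the exact complexity of Problem 2. Our lower bounds also say nothing about randomized algorithms, or about algorithms which inspect the matrix in other ways.

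\section{Preliminaries}
\label{sec:prelims}

\textbf{General notation.} We write $[n]=\{1,\ldots,n\}$, $\1$ for the all-ones vector, and $\1_S$ for the indicator of $S$. The entrywise product is $\circ$. Inequalities and $\exp$ act entrywise on vectors, and logarithms are natural. We call the entries of $\ma x$ the \emph{loads} of $x$.

\textbf{Oracle model.} A query is an arbitrary real vector $z$ with a choice of side, and its answer is the exact vector $\ma z$ or $\ma^\top z$. For Problem 2, the matrix queried is $[\mc\ \mpp]$. A round is a batch of queries, which may depend on the answers from earlier rounds. In lower bounds, all other computation is free. In upper bounds, we count exact operations on reals, including $\exp$ and $\log$. A $\Lambda$-approximation of $\opt$ is a number in $[\opt,\Lambda\cdot\opt]$. A solution to either program in \eqref{eq:pc} within a factor $\Lambda$ of optimal yields one.

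\textbf{Initialization.} One product gives the column sums $c=\ma^\top\1$. Define $\mu:=1/\min_ic_i$ and $x^0_i:=1/(nc_i)$.

\begin{fact}\label{fact:init}
We have $\mu\le\opt\le m\mu$, $\ma x^0\le\1$, and $\no{x^0}\le\mu$. If $x\ge0$ and $\ma x\le\rho\1$, then $\no{x}\le\rho\cdot\opt$ and $x\le mn\rho\,x^0$.
\end{fact}

Indeed, each $e_i/c_i$ is a feasible packing, $x^0$ is their average, and $\mu\1$ is a feasible cover. For the last claim, $c_ix_i\le\no{\ma x}\le m\rho$.

\section{Packing and covering with fewer iterations}
\label{sec:algo}

In this section we prove Theorem~\ref{thm:upper}. The algorithm alternates two procedures. The first converges at rate $1/\eps$ as long as the loads of $x$ are bounded. The second restores that bound, and pays for itself out of the decrease in $\no{x}$.

\subsection{A step for bounded loads}

Given $x\ge0$, $y>0$ and a step size $\eta>0$, define
\begin{equation}\label{eq:step}
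\tx=x\circ\exp\Par{\eta(\1-\ma^\top y)},\quad
y^+=y\circ\exp\Par{\eta(\ma\tx-\1)},\quad
x^+=x\circ\exp\Par{\eta(\1-\ma^\top y^+)}.
\end{equation}
The following potential inequality needs no bound on $\ma^\top y$, because a coordinate of $x$ on which $\ma^\top y$ is large is damped exponentially. Its proof is a Taylor expansion, given in Appendix~\ref{app:step}.

\begin{lemma}\label{lem:step}
Let $\rho\ge1$ and $\eta\le\frac1{2\rho}$, and suppose $e^\eta\ma x\le\rho\1$. Then the vectors in \eqref{eq:step} satisfy
\[\no{x^+}+\no{y^+}+\eta\no{y^+}\le\no{x}+\no{y}+\eta\no{\tx}.\]
\end{lemma}

\subsection{Removing large loads}

Algorithm~\ref{alg:trim} raises the weight of every overloaded row by a factor $\beta$ per iteration. It may therefore overshoot by a factor $\beta$. This costs nothing, since it only acts on rows whose load exceeds $\beta$.

\begin{algorithm}[ht]
\caption{$\Trim(x,\beta,\zeta)$}\label{alg:trim}
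\begin{algorithmic}[1]
\STATE \textbf{Input:} $\beta\ge2$, $\zeta\in(0,\opt]$, $x\ge0$ with $\ma x\le\beta^2\1$
\STATE $z\gets\zeta\1$, $x'\gets x\circ\exp(-\ma^\top z)$
\WHILE{$S:=\{j\in[m]\mid[\ma x']_j>\beta\}$ is nonempty}
\STATE $z_j\gets\beta z_j$ for all $j\in S$, then $x'\gets x\circ\exp(-\ma^\top z)$
\ENDWHILE
\RETURN $(x',z)$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:trim}
$\Trim$ uses $O(1+\log(\opt/\zeta)/\log\beta)$ products. Its output satisfies $\ma x'\le\beta\1$ and $\no{x'}+\no{z}\le\no{x}+m\zeta$.
\end{lemma}
\begin{proof}
Let $z^r$ and $x^r$ be the values of $z$ and $x'$ after $r$ iterations. Since $x^r$ decreases with $r$, the set $S$ only shrinks. So a row $j$ which is still overloaded after $r$ iterations has $z^r_j=\beta^r\zeta$. Using $ue^{-u}\le1$,
\[\beta<[\ma x^r]_j\le\sum_ix_i\ma_{ji}\exp(-\ma_{ji}z^r_j)\le\frac{\no{x}}{z^r_j}\le\frac{\beta^2\,\opt}{\beta^r\zeta}.\]
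This bounds the number of iterations. For the cost, let $a^r=\ma^\top z^r$, so that $a^r\le a^{r+1}\le\beta a^r$. Only overloaded rows are raised, and hence
\[\beta\Par{\no{z^{r+1}}-\no{z^r}}\le\inprod{z^{r+1}-z^r}{\ma x^r}=\sum_ix_ie^{-a^r_i}(a^{r+1}_i-a^r_i)\le\sum_ix_i\int_{a^r_i}^{a^{r+1}_i}e^{-s/\beta}ds.\]
Sum over $r$, and let $a=\ma^\top z$ for the final $z$. After dividing by $\beta$ we obtain
\[\no{z}-m\zeta\le\sum_ix_i(1-e^{-a_i/\beta})\le\sum_ix_i(1-e^{-a_i})=\no{x}-\no{x'}.\qedhere\]
\end{proof}

\subsection{Algorithm and analysis}

\begin{algorithm}[ht]
\caption{$\PackCover(\ma,\eps)$}\label{alg:main}
\begin{algorithmic}[1]
\STATE $L\gets8+\log\frac{mn}\eps$, $\beta\gets L^{1/3}$, $R\gets\lceil\frac{15L}{\eps\log\beta}\rceil$, $J\gets\lceil2\beta^2\log\beta\rceil$, $\eta\gets\frac{\log\beta}J$, $\tau\gets R\log\beta$
\STATE $x\gets x^0$, $y\gets\frac\mu m\1$, $X\gets0$, $Y\gets0$
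\FOR{$R$ phases}
\FOR{$J$ steps}
\STATE Compute $\tx,y^+,x^+$ by \eqref{eq:step}
\STATE $X\gets X+\eta\tx$, $Y\gets Y+\eta y^+$, $x\gets x^+$, $y\gets y^+$
\ENDFOR
\STATE $(x,z)\gets\Trim(x,\beta,\frac\mu{mR})$, $Y\gets Y+z$
\ENDFOR
\RETURN $\hat x=\frac X{\tau+3L}$ and $\hat y=\frac Y{\tau-3L}$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Note that $\beta\ge2$, $\eta\le\frac1{2\beta^2}$, and $\frac{15L}\eps\le\tau\le\frac{16L}\eps$. Every phase starts with $\ma x\le\beta\1$. A step multiplies each coordinate of $x$ by at most $e^\eta$, and $e^{\eta J}=\beta$. So Lemma~\ref{lem:step} applies to every step with $\rho=\beta^2$, every $\tx$ has loads at most $\beta^2$, and every call to $\Trim$ has a valid input.

Consider the potential $\Phi=\no{x}+\no{y}+\no{Y}-\no{X}$, which is initially at most $2\mu$. By Lemma~\ref{lem:step}, steps do not increase it. By Lemma~\ref{lem:trim}, each of the $R$ calls to $\Trim$ increases it by at most $\mu/R$. At termination we therefore have
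\begin{equation}\label{eq:potential}
\no{x}+\no{y}+\no{Y}\le\no{X}+3\mu.
\end{equation}
The updates also telescope, giving
\begin{equation}\label{eq:telescope}
x=x^0\circ\exp(\tau\1-\ma^\top Y),\qquad y=\frac\mu m\exp(\ma X-\tau\1).
\end{equation}

We first check feasibility. Fact~\ref{fact:init} gives $x\le mn\beta\,x^0$, and $\log(mn\beta)\le3L$. So \eqref{eq:telescope} implies $\ma^\top Y\ge(\tau-3L)\1$. Fact~\ref{fact:init} also gives $\no{X}\le\tau\beta^2m\mu$. By \eqref{eq:potential}, each coordinate of $y$ then satisfies
\[\frac m\mu y_j\le m(\tau\beta^2m+3)\le4m^2\tau\beta^2\le\frac{64m^2L^{5/3}}\eps\le e^{3L}.\]
So \eqref{eq:telescope} implies $\ma X\le(\tau+3L)\1$, and both outputs are feasible.

Next, $\mu\le\opt\le\no{\hat y}$. Substituting in \eqref{eq:potential} yields $(\tau-6L)\no{\hat y}\le(\tau+3L)\no{\hat x}$. The ratio of the two values is thus at most $1+\frac{9L}{\tau-6L}\le1+\eps$.

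Finally, there are $R=O(\frac L{\eps\log L})$ phases. Each makes $O(J)=O(L^{2/3}\log L)$ products in its steps, and $O(1+\frac{\log(m^2R)}{\log\beta})$ products in $\Trim$. Both quantities are $O(\frac L{\log L})$.
\end{proof}

\section{A lower bound for packing and covering}
\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. We work with the covering form of \eqref{eq:pc}, so rows are variables and columns are constraints. We first show that a chain of $T$ hidden splits takes $T$ rounds to traverse. The remaining task is to build a long chain which keeps the matrix nonnegative, and whose last term changes the optimum.

\subsection{Chains and the resisting oracle}
\label{ssec:oracle}

A \emph{template} starts with some \emph{initial classes} of rows and of columns, each of weight $1$. A \emph{split with odds $a>0$} replaces a current class $S$ by two classes $S'$ and $S''$. These receive fractions $\frac a{1+a}$ and $\frac1{1+a}$ of its weight, respectively. The classes left after all splits are the \emph{types}, and we identify each class with the set of types descending from it. The \emph{split vector} of the split is $\1_{S'}-a\1_{S''}$, a vector indexed by the types on that side.

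A \emph{chain of length $T$} is a sequence $h_0,\ldots,h_T$ which alternates between the row side and the column side. Here $h_0$ is the indicator of an initial class, and $h_1,\ldots,h_T$ are the vectors of all the splits, in the order they are performed. For vectors on opposite sides, $h\otimes h'$ is their outer product, oriented according to their sides. A \emph{chain matrix} is a matrix indexed by types, of the form
\begin{equation}\label{eq:chain}
\mw=\mw_0+\sum_{t\in[T]}c_t\,h_{t-1}\otimes h_t,
\end{equation}
where $\mw_0$ is constant on each product of initial classes. For Problem 2, each initial column class is labeled as packing or covering.

\begin{proposition}\label{prop:oracle}
Consider a template with at most $M$ initial classes on each side, in which every type has weight at least $\delta$. Let $\mw,\mw'$ be nonnegative matrices of the form \eqref{eq:chain} which differ only in $c_T$, and let $n>2MqT^2/\delta$. For any deterministic algorithm making fewer than $T$ rounds of at most $q$ queries, there are two nonnegative $n\times n$ matrices on which it receives the same answers, and whose optimal values equal those of $\mw$ and $\mw'$. This holds for both \eqref{eq:pc} and \eqref{eq:mixed}.
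\end{proposition}
\begin{proof}
We give each class $S$ a membership vector $\phi_S\in[0,1]^n$. On each side, the initial classes get the indicators of a partition of $[n]$ into parts of size at least $\frac n{2M}$. Every split will satisfy $\phi_{S'}+\phi_{S''}=\phi_S$, so each index ends up with a probability distribution over types. The $n\times n$ matrix corresponding to $\mw$ is
\[\overline\mw:=\sum_{\sigma,\sigma'}\mw_{\sigma\sigma'}\,\phi_\sigma\phi_{\sigma'}^\top=\overline\mw_0+\sum_{t\in[T]}c_t\,\bar h_{t-1}\otimes\bar h_t.\]
Here $\sigma$ and $\sigma'$ range over row and column types, and $\bar h_t=\phi_{S'}-a\phi_{S''}$ for the $t^{\text{th}}$ split. The matrix $\overline\mw$ is nonnegative, and $\overline\mw_0$ and $\bar h_0$ are known from the start.

The oracle performs the $t^{\text{th}}$ split after seeing the queries of round $t$. Let $Z$ consist of $\1$ and all queries so far which are indexed by the side being split. Then $|Z|\le qT$. The oracle takes $\phi_{S'}$ to be a vertex of the polytope
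\[\left\{\phi\ \Big|\ 0\le\phi\le\phi_S,\ \inprod\phi z=\tfrac a{1+a}\inprod{\phi_S}z\text{ for all }z\in Z\right\},\]
which contains $\frac a{1+a}\phi_S$. This makes $\bar h_t$ orthogonal to $Z$. It then answers round $t$ using only $\overline\mw_0$ and the first $t$ terms of the sum. Once the algorithm stops, it performs the remaining splits by the same rule. Every omitted term involves only vectors $\bar h_r$ with $r\ge t$, and these are orthogonal to the queries of round $t$ on their side. So all answers are correct for $\overline\mw$. No answer uses $c_T$, so they are correct for $\overline{\mw'}$ too.

Call an index \emph{pure} if it belongs entirely to one type. At a vertex, at most $|Z|$ coordinates lie strictly between their bounds, so at most $qT^2$ indices are not pure. Since $\1\in Z$, every type has $\no{\phi_\sigma}\ge\frac{\delta n}{2M}>qT^2$. Hence every type has a pure index.

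Given a solution $y$ for $\overline\mw$, the vector $(\inprod{\phi_\sigma}y)_\sigma$ has the same $\ell_1$ norm. It satisfies each constraint of $\mw$, because that constraint is a pure column of $\overline\mw$. Conversely, place a solution for $\mw$ on pure rows. Each constraint of $\overline\mw$ then takes a value which is a convex combination of the values of constraints of $\mw$ from one initial class, so it is satisfied. The optimal values therefore agree, and likewise for $\mw'$.
\end{proof}

Our templates will have integer parameters $k,\ell\ge1$ and a real parameter $B\ge4k$, and will satisfy
\begin{equation}\label{eq:small}
M\le\ell B^2,\qquad T\le\ell B^3,\qquad\delta\ge\ell^{-2}B^{-10k}.
\end{equation}
In that case $2MqT^2/\delta<q\ell^5B^{20k}$. So Proposition~\ref{prop:oracle} applies whenever
\begin{equation}\label{eq:fits}
q\le n^{1/4},\qquad\ell\le n^{1/10},\qquad B^{80k}\le n.
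\end{equation}

\subsection{A gadget of quadratic length}
\label{ssec:gadget}

The gadget has $k$ levels of $k$ steps each. Within a level, every step shrinks a row class by a factor $\textup{poly}(B)$ and barely shrinks a column class. After $k$ steps the row class is too small to continue. We then move to a fresh row class, at the price of shrinking the column class by a factor $O(B)$.

Fix $k\ge1$, $B\ge4k$ and $0<\gamma\le\frac1B$, and let $N=k^2$. Let $U$ be an initial column class, and put $H_{-1}=U$. For $t=0,\ldots,N$, split $H_{t-1}$ into $H_t$ and $K_t$ with odds
\[a_t=\begin{cases}\gamma&t\in\{0,N\},\\1/B&0<t<N\text{ and }k\text{ divides }t,\\B&\text{otherwise.}\end{cases}\]
The split vectors are $w_t=\1_{H_t}-a_t\1_{K_t}$. We also allow a \emph{starting} variant, in which the split at $t=0$ is omitted, $H_0=U$, $K_0=\emptyset$, and $w_0=\1_U$. We call $H_N$ the \emph{hard} type.

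Introduce $k$ new initial row classes. For $t=(s-1)k+1,\ldots,sk$, split the $s^{\text{th}}$ of them repeatedly with odds $b=\frac1{2B^2}$, each time continuing with the first part $S'$. Let $u_t$ be the resulting split vectors. We call the last part $S'$ in each of the $k$ classes a \emph{special} row. On these rows and the columns of $U$, define
\begin{equation}\label{eq:gadget}
\mg:=\1\1^\top+B\sum_{t\in[N]}u_t\,(w_{t-1}-w_t)^\top.
\end{equation}
The rank-one terms of the sum join consecutive vectors in the sequence $w_0,u_1,w_1,\ldots,u_N,w_N$.

\begin{lemma}\label{lem:gadget}
The gadget with parameters $(B,\gamma)$ has the following properties.
\begin{enumerate}
\item $\mg$ is nonnegative, and stays so if $w_N$ is replaced by $0$ in \eqref{eq:gadget}.
\item Every entry in the hard column is $1$.
\item The $k$ special rows sum to $k\1_U+B(w_0-w_N)$.
\item Every type has weight at least $\gamma^2B^{-3k}$.
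\end{enumerate}
\end{lemma}
\begin{proof}
Every $w_t$ equals $1$ on the hard type, which gives the second claim. Now fix the $s^{\text{th}}$ row class, and let $t_0=(s-1)k$ and $p_t=B(w_{t_0}-w_t)$. Its special row has all of its $u_t$ equal to $1$, so that row is $\1_U+p_{t_0+k}$. Summing over $s$ gives the third claim.

Any other row type in this class is the second part of some split $t+1$, with $t_0\le t<t_0+k$. That row equals
\[\1_U+p_t-b(p_{t+1}-p_t).\]
We check nonnegativity on three sets of columns.
\begin{itemize}
\item Outside $H_{t_0}\cup K_{t_0}$, all the $p_t$ vanish.
\item On $K_{t_0}$, we have $p_{t_0}=0$, and $p_t=-Ba_{t_0}\in[-1,0]$ for all $t>t_0$. So every entry is either $1-Ba_{t_0}$ or $1+bBa_{t_0}$.
\item On $H_{t_0}$, we have $-B\le w_t\le1$, so $0\le p_t\le B(1+B)\le1/b$. The special row is at least $1$, and the others are at least $1-bp_{t+1}\ge0$.
\end{itemize}
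These statements about $p_t$ remain true when $w_N$ is replaced by $0$. This proves the first claim.

Each part of a row split keeps at least a $B^{-3}$ fraction of the weight, and each row class is split $k$ times. For the columns, $H_t$ keeps a fraction at least $\frac\gamma2$, $\frac1{2B}$ or $e^{-1/B}$ of the weight, in the three cases defining $a_t$. Each $K_t$ gets at least a $\frac1{2B}$ fraction of its parent. Since $N/B\le k/4$, every column type has weight at least $\frac{\gamma^2}4(2B)^{-k}e^{-k/4}\ge\gamma^2B^{-3k}$.
\end{proof}

\subsection{Linking gadgets}
\label{ssec:link}

To gain a factor $1/\eps$, we place $\ell$ gadgets in series. They are linked so that passing through a gadget costs the same as bypassing it, and only the end of the series affects the optimum. Set
\[B=4k,\qquad\gamma=\frac1{B(\ell+1)}.\]
Take initial column classes $U_1,\ldots,U_{\ell+1}$. For each $r\in[\ell]$, place a gadget with parameters $(B,\gamma)$ on $U_r$, using the starting variant for $r=1$. Its rows are zero outside $U_r$. Write $\win^r$ and $\wout^r$ for its vectors $w_0$ and $w_N$. Split $U_{\ell+1}$ once with odds $\gamma$, let $\win^{\ell+1}$ be the split vector, and call the first part hard. Then
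\begin{equation}\label{eq:inout}
-\gamma\le\win^r\le1,\qquad-\gamma\le\wout^r\le1,\qquad\win^r-\wout^r\ge-\gamma.
\end{equation}
The last inequality holds because $\win^r=1$ on the support of $\wout^r$.

For each $r\in[\ell]$, add an initial row class $D_r$, the \emph{link}. Split it once with odds $\gamma$, and let $G_r$ be the first part and $g_r$ the split vector. The rows of this link are given by
\begin{equation}\label{eq:link}
\1_{D_r}\Par{\gamma\1_{U_r}+\1_{U_{r+1}}}^\top+g_r\Par{\wout^r-\win^{r+1}}^\top.
\end{equation}
Call the resulting matrix $\mw$. Let $\mw'$ be the same matrix, with $\win^{\ell+1}$ replaced by $0$ in the last link.

On $G_r$ we have $g_r=1$, and the entries of \eqref{eq:link} are $\gamma+\wout^r$ and $1-\win^{r+1}$. On the other part we have $g_r=-\gamma$, and the entries are $\gamma(1-\wout^r)$ and $1+\gamma\win^{r+1}$. So both matrices are nonnegative, by \eqref{eq:inout} and Lemma~\ref{lem:gadget}. They are chain matrices for the chain
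\[\1_{U_1}=\win^1,\ \ldots,\ \wout^1,\ g_1,\ \win^2,\ \ldots,\ \wout^\ell,\ g_\ell,\ \win^{\ell+1}\]
of length $T=\ell(2k^2+2)$, and they differ only in the last coefficient.

\begin{lemma}\label{lem:gap}
We have $\opt(\mw')\le\ell+\frac14$ and $\opt(\mw)\ge\frac{\ell+1}{1+\gamma}\ge\ell+\frac34$.
\end{lemma}
\begin{proof}
For $\mw'$, put weight $\frac1B$ on each special row, $\frac34$ on each $G_r$ with $r<\ell$, and $1$ on $G_\ell$. Since $\frac kB=\frac14$, the total is $\ell+\frac14$. The row $G_\ell$ covers $U_{\ell+1}$. For $r\le\ell$, the coverage of $U_r$ by its gadget, by $G_r$ and by $G_{r-1}$ is at least
\begin{equation}\label{eq:cover}
\Par{\tfrac14+\win^r-\wout^r}+\tfrac34\Par{\gamma+\wout^r}+\tfrac34\Par{1-\win^r}=1+\tfrac14\Par{\win^r-\wout^r}+\tfrac34\gamma\ge1.
\end{equation}
For $r=1$ there is no row $G_0$, but the third term is then zero.

For $\mw$, add up the $\ell+1$ hard columns. The sum is $1$ on each gadget row, by Lemma~\ref{lem:gadget}. It is $1+\gamma$ on each link row, since $\wout^r$ and $\win^{r+1}$ both equal $1$ on their hard types. Every cover $y$ therefore has $(1+\gamma)\no{y}\ge\ell+1$. The final inequality uses $\gamma(\ell+1)\le\frac14$.
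\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\ell=\lfloor\frac1{3\eps}\rfloor$, and let $k$ be the largest integer with $(4k)^{80k}\le n$. Then $k=\Theta(\log n/\log\log n)$ and \eqref{eq:fits} holds. The template has $M=\ell(k+1)$ and $\delta\ge\gamma^2B^{-3k}\ge\ell^{-2}B^{-3k-3}$, so \eqref{eq:small} holds as well. By Lemma~\ref{lem:gap}, the two optimal values differ by a factor at least
\begin{equation}\label{eq:ratio}
\frac{\ell+3/4}{\ell+1/4}\ge1+\frac2{5\ell}>1+\eps.
\end{equation}
Proposition~\ref{prop:oracle} shows that the algorithm needs at least $T\ge2\ell k^2$ rounds.
\end{proof}

\section{A lower bound for mixed packing and covering}
\label{sec:mixed}

We now prove Theorem~\ref{thm:mixed}. In Section~\ref{sec:lower}, each level hid one useful variable behind $k$ steps. With packing constraints available, we can hide it behind an entire transposed gadget, which has $k^2$ steps.

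Keep $k$, $\ell$, $B=4k$, $\gamma$, the classes $U_1,\ldots,U_{\ell+1}$, and the split of $U_{\ell+1}$. All of these columns are covering constraints. For each $r\in[\ell]$, we replace the gadget on $U_r$ by the following structure.

\textbf{Covering constraints.} Split $U_r$ repeatedly as in Section~\ref{ssec:gadget}, but only $k+1$ times, with odds $\gamma,\frac1B,\ldots,\frac1B,\gamma$. Call the split vectors $w_0,\ldots,w_k$, and call the innermost type hard. For $r=1$, again omit the first split and let $w_0=\1_{U_1}$. Put $\win^r=w_0$ and $\wout^r=w_k$, so that \eqref{eq:inout} still holds.

\textbf{Variables and packing constraints.} For each $s\in[k]$, introduce an initial class $V$ of variables. Build a gadget $\mg$ with parameters $(B^2,B^{-2})$, with $V$ in the role of $U$, and not in the starting variant. Write $v_0,\ldots,v_N$ for the vectors splitting $V$. The rows of $\mg$ become packing constraints: the matrix $\mpp$ contains the block $B\mg^\top$ on the variables $V$, and these constraints involve no other variables. We call the $k$ constraints coming from special rows special. The variables of $V$ cover $U_r$ according to
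\begin{equation}\label{eq:level}
\1_V\1_{U_r}^\top+B\Par{v_0w_{s-1}^\top-v_Nw_s^\top},
\end{equation}
and they cover nothing else.

\textbf{Links and a common budget.} Add the links \eqref{eq:link} as before. Finally, add one more initial class, which is never split, holding the packing constraint $f/F$. Here $f$ is $1$ on link variables and $\frac34$ on all other variables, and $F=\ell+\frac14-\frac\ell{16}$.

Let $\mw$ be the resulting matrix $[\mc\ \mpp]$. Let $\mw'$ be obtained from it by replacing $\win^{\ell+1}$ by $0$.

\begin{lemma}\label{lem:mixed-chain}
$\mw$ and $\mw'$ are nonnegative chain matrices of length $T=\ell(2k^3+2k+2)$ which differ only in the last coefficient. Their template satisfies \eqref{eq:small}.
\end{lemma}
\begin{proof}
For nonnegativity, only \eqref{eq:level} is new. All entries of $w_{s-1}$ and $w_s$ lie in $[-\frac1B,1]$. Consider an entry of \eqref{eq:level}. If $v_0\ne1$ there, then $v_0=-B^{-2}$ and $v_N=0$, so the entry is at least $1-\frac1B$. If $v_0=1$ and $w_s=0$, the entry is $1+Bw_{s-1}\ge0$. If $v_0=1$ and $w_s\ne0$, then $w_{s-1}=1$ and $v_Nw_s\le1$, so the entry is at least $1$.

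Between $w_{s-1}$ and $w_s$, the chain runs
\[w_{s-1},\ v_0,\ u_1,\ v_1,\ \ldots,\ u_N,\ v_N,\ w_s,\]
where the $u_t$ split the packing constraints of $\mg$. This alternates between constraints and variables. Every term of \eqref{eq:level} and of $B\mg^\top$ is either constant on initial classes or joins two neighbors in this sequence. There are $k$ such segments of length $2k^2+2$ for each $r$, and each link adds $2$ to the length.

There are $\ell(k+1)$ initial classes of variables and $\ell k^2+\ell+2$ of constraints, and both numbers are at most $\ell B^2$. Also $T\le6\ell k^3\le\ell B^3$. By Lemma~\ref{lem:gadget}, the types inside the transposed gadgets have weight at least $B^{-6k-4}$. All other types have weight at least $\frac{\gamma^2}4(2B)^{-k}\ge\ell^{-2}B^{-3k-3}$.
\end{proof}

\begin{lemma}\label{lem:mixed-gap}
We have $\lambda^\star(\mw')\le1$ and $\lambda^\star(\mw)\ge\frac{\ell+3/4}{\ell+1/4}$.
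\end{lemma}
\begin{proof}
For $\mw'$, put weight $\frac1B$ on the hard type of each class $V$, weight $\frac34$ on each $G_r$ with $r<\ell$, and weight $1$ on $G_\ell$. The hard type of $V$ has $v_0=v_N=1$. So by \eqref{eq:level}, the $k$ classes attached to $U_r$ together cover it by $\frac14+\win^r-\wout^r$. The calculation \eqref{eq:cover} then shows that all covering constraints hold. By the second claim of Lemma~\ref{lem:gadget}, each packing constraint of each gadget has load exactly $1$. The total weight is $\ell+\frac14$, of which $\frac\ell4$ lies outside the links. Hence $\inprod fy=F$, and the common budget is met.

For $\mw$, let $\kappa$ be the sum of the $\ell+1$ hard covering columns, and let $\pi$ be the sum of the $\ell k^2$ special packing columns. On a class $V$, \eqref{eq:level} and the third claim of Lemma~\ref{lem:gadget} give
\[\kappa=\1+B(v_0-v_N),\qquad B^{-2}\pi=\frac1B\Par{k\1+B^2(v_0-v_N)}=\tfrac14\1+B(v_0-v_N).\]
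So $\kappa=f+B^{-2}\pi$ on $V$. On the links, $\kappa=(1+\gamma)f$ and $\pi=0$. Therefore $\kappa\le(1+\gamma)(f+B^{-2}\pi)$ everywhere. If $y\ge0$ satisfies $\mc^\top y\ge\1$ and $\mpp^\top y\le\lambda\1$, then
\[\ell+1\le\inprod\kappa y\le(1+\gamma)\lambda\Par{F+\frac{\ell k^2}{B^2}}=(1+\gamma)\lambda\Par{\ell+\tfrac14}.\]
The claim follows from $\frac{\ell+1}{1+\gamma}\ge\ell+\frac34$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
Choose $\ell$ and $k$ as in the proof of Theorem~\ref{thm:lower}. By Lemma~\ref{lem:mixed-gap} and \eqref{eq:ratio}, $\lambda^\star(\mw')\le1$ and $\lambda^\star(\mw)>1+\eps$. By Lemma~\ref{lem:mixed-chain} and Proposition~\ref{prop:oracle}, the algorithm needs at least $T\ge2\ell k^3$ rounds.
\end{proof}

\appendix

\section{Deferred proof from Section~\ref{sec:algo}}
\label{app:step}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Let $a=\ma^\top y$, $a^+=\ma^\top y^+$ and $d=\eta(\ma\tx-\1)$, and define $\chi=\sum_jy_j(e^{d_j}-1)^2$. Since $0\le\ma\tx\le e^\eta\ma x\le\rho\1$, we have $|d_j|\le\frac12$ for all $j$. In particular $y^+\ge y/2$, so $a^+\ge a/2$.

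We have $x_i^+=\tx_i\exp(-\eta(a^+_i-a_i))$. By Taylor's theorem,
\[x^+_i\le\tx_i-\eta\tx_i(a^+_i-a_i)+\frac{\eta^2}2(a_i^+-a_i)^2\max(\tx_i,x^+_i).\]
The maximum is at most $e^\eta x_ie^{-\eta a_i/2}$. By Cauchy--Schwarz, $(a^+_i-a_i)^2\le a_i\sum_j\ma_{ji}y_j(e^{d_j}-1)^2$. Since $\eta a_ie^{-\eta a_i/2}\le1$, the second-order terms sum to at most
\[\frac\eta2\sum_j[e^\eta\ma x]_j\,y_j(e^{d_j}-1)^2\le\frac{\eta\rho}2\chi\le\frac\chi4.\]
Hence
\begin{equation}\label{eq:a1}
\no{x^+}\le\no{\tx}-\eta\inprod{\ma\tx}{y^+-y}+\frac\chi4.
\end{equation}
Next, $x_i=\tx_ie^{-\eta(1-a_i)}\ge\tx_i(1-\eta(1-a_i))$. Summing over $i$,
\begin{equation}\label{eq:a2}
\no{\tx}\le\no{x}+\eta\no{\tx}-\eta\inprod{\ma\tx}y.
\end{equation}
Finally, $r\log r\ge(r-1)+\frac14(r-1)^2$ for $r\in(0,2]$, because the left side has second derivative at least $\frac12$ there. Applying this with $r=e^{d_j}$,
\begin{equation}\label{eq:a3}
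\eta\inprod{\ma\tx}{y^+}-\eta\no{y^+}=\sum_jy_je^{d_j}d_j\ge\no{y^+}-\no{y}+\frac\chi4.
\end{equation}
Adding \eqref{eq:a1} and \eqref{eq:a2} gives $\no{x^+}\le\no{x}+\eta\no{\tx}-\eta\inprod{\ma\tx}{y^+}+\frac\chi4$. Substituting \eqref{eq:a3} proves the lemma.
\end{proof}

\section{Large approximation ratios}
\label{app:ratio}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
\textbf{Upper bound.} If $\Lambda\le\max(e^4,\log n)$, use Theorem~\ref{thm:upper} with $\eps=\frac13$. Otherwise we give an algorithm with a tradeoff of the kind known from \cite{BBR04,KW05}. Let $\beta=\sqrt\Lambda$ and $R=\lceil2\log(n^2\beta)/\log\beta\rceil$. Starting from $x=x^0$ and $Y=0$, repeat $R$ times:
\[(x,z)\gets\Trim\Par{\beta x,\beta,\tfrac\mu{nR}},\qquad Y\gets Y+z.\]
By Lemma~\ref{lem:trim}, this uses $O((\log n/\log\Lambda)^2)$ products, and $\ma x\le\beta\1$ holds throughout. At the end, $x=\beta^Rx^0\circ\exp(-\ma^\top Y)$, and $x\le n^2\beta\,x^0$ by Fact~\ref{fact:init}. So every entry of $\ma^\top Y$ is at least $\frac R2\log\beta\ge R$.

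Let $\nu$ be the maximum of $\mu$ and of $\no{x}/\beta$ over all iterates, so that $\nu\le\opt$. Summing the cost bound of Lemma~\ref{lem:trim},
\[\no{Y}\le\mu+\no{x^0}+R(\beta-1)\beta\nu\le R\beta^2\nu.\]
Thus $Y/R$ is a feasible cover of value at most $\Lambda\cdot\opt$.

\textbf{Lower bound.} At least one query is always needed, which suffices when $(4\Lambda)^{80}>n$. Otherwise, let $k\ge1$ be the largest integer with $(4\Lambda k)^{80k}\le n$. Then $k=\Omega(\log n/\log(\Lambda\log n))$. Put $B=4\Lambda k$, and let $\mw$ be a single starting gadget with parameters $(B,\frac1B)$. Let $\mw'$ be obtained from it by replacing $w_N$ by $0$.

By Lemma~\ref{lem:gadget}, these are nonnegative chain matrices of length $2k^2$, and \eqref{eq:small} and \eqref{eq:fits} hold with $\ell=1$. The hard column of $\mw$ is all ones, so $\opt(\mw)\ge1$. The special rows of $\mw'$ sum to $(k+B)\1_U$, so $\opt(\mw')\le\frac kB=\frac1{4\Lambda}$. By Proposition~\ref{prop:oracle}, a $\Lambda$-approximation needs at least $2k^2$ rounds.
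\end{proof}

\end{document}
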